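\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\title{Stable Hamiltonian structures in dimension three satisfy the h-principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\supp}{{\rm supp\,}}
\newcommand{\inn}{{\rm int\,}}
\newcommand{\SHS}{\mathcal{SHS}}
\newcommand{\HS}{\mathcal{HS}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\maketitle

\section{Introduction}\label{sec:intro}

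By the work of Thurston--Winkelnkemper~\cite{TW} and Giroux~\cite{Gir},
isotopy classes of contact structures on a closed oriented $3$-manifold
correspond to open books up to positive stabilization. Cieliebak and
Volkov~\cite{CV1,CV2} carried three parts of this correspondence over to
stable Hamiltonian structures, using open books with a sign attached to each
binding component:

(1) For any open book, any signs and any cohomology class there is a supported
stable Hamiltonian structure with these signs and this class.

(2) This structure is unique up to stable homotopy.

(3) Each stable homotopy class arises in this way, for some open book and some
signs.

Statement (3) is the main theorem of~\cite{CV2}. It does not say which open
books and signs can be used, nor when two open books give the same class. We
determine the weak homotopy type of the space $\SHS_\eta(M)$ of stable
Hamiltonian structures in a cohomology class $\eta$, and deduce that the signs
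are not needed.

\begin{theorem}\label{thm:main}
Let $M$ be a closed oriented $3$-manifold and $\eta\in H^2(M;\R)$. Taking the
Reeb vector field defines a weak homotopy equivalence from $\SHS_\eta(M)$ to the
space of nowhere vanishing vector fields on $M$. In particular, two stable
Hamiltonian structures are stably homotopic if and only if they have the same
cohomology class and their Reeb fields are homotopic through nowhere vanishing
vector fields.
\end{theorem}

For open books this gives the following sharp form of (3), together with the
missing fourth part of the correspondence.

\begin{corollary}\label{cor:book}
A stable Hamiltonian structure $(\om,\lambda)$ is stably homotopic to one that is
positively supported by a given open book if and only if $\ker\lambda$ is
homotopic, as a cooriented plane field, to the contact structure of that open
book. Such an open book always exists. It can be chosen to have planar pages, or
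alternatively to have connected binding.
\end{corollary}

\begin{corollary}\label{cor:stab}
Two cohomologous stable Hamiltonian structures, each positively supported by an
open book, are stably homotopic if and only if the two open books become
isotopic after one negative and finitely many positive stabilizations of each.
\end{corollary}

\begin{corollary}\label{cor:contact}
Every exact stable Hamiltonian structure is stably homotopic to
$(d\alpha,\alpha)$ for a positive contact form $\alpha$. Two positive contact
forms are stably homotopic if and only if their kernels are homotopic as
cooriented plane fields. In particular, the standard contact form on $S^3$ is
stably homotopic to an overtwisted one.
\end{corollary}

{\bf Definitions. }
Throughout, $M$ is a closed, connected, oriented $3$-manifold. A {\em Hamiltonian
structure} is a closed nowhere vanishing $2$-form $\om$. A {\em framing} of $\om$
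is a $1$-form $\lambda$ with $\lambda\wedge\om>0$. A framing {\em stabilizes}
$\om$ if
$$
   d\lambda=f\om
$$
for a function $f$, and then $(\om,\lambda)$ is a {\em stable Hamiltonian
structure (SHS)}. Its {\em Reeb field} $R$ is given by $i_R\om=0$ and
$\lambda(R)=1$. We write $\HS_\eta(M)$ and $\SHS_\eta(M)$ for the spaces of
Hamiltonian structures and of SHS with $[\om]=\eta$, in the $C^\infty$-topology.
A {\em stable homotopy} is a smooth path in $\SHS_\eta(M)$, and {\em exact}
means $\eta=0$.

An open book with binding $B$ and fibration $\pi:M\setminus B\to S^1$ {\em
supports} $(\om,\lambda)$ if $d\pi\wedge\om>0$. The Reeb field is then tangent to
$B$, and the sign of a component of $B$ records whether $R$ orients it as the
boundary of a page. If all signs are positive, the SHS is {\em positively
supported}.

\medskip
{\bf Earlier work. }
Without the stability condition, Theorem~\ref{thm:main} is McDuff's
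h-principle~\cite{McD}, which we use. For SHS, Cieliebak and Volkov~\cite{CV1}
proved surjectivity on $\pi_0$ and showed that the set of stable homotopy classes
is discrete. Cardona and Rechtman~\cite{CR} obtained a dynamical counterpart of
(3): a $C^1$-dense set of SHS admits Birkhoff sections. None of these results
classifies SHS up to stable homotopy.

Our theorem runs against what was expected. The arXiv version of~\cite{CV1} shows
that on $S^3$ the map from homotopy classes of positive contact forms to stable
homotopy classes is not bijective. It argues further, assuming foundations for
symplectic field theory and invoking its invariance under stable homotopies, that
this map is injective and not surjective. This is the source of the statement in
the introduction of~\cite{CV2} that positive signs cannot be achieved in (3).
Corollary~\ref{cor:contact} agrees with the unconditional result and disproves
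the conditional conclusion: the map is surjective and not injective. So no
invariant that separates the tight sphere from the overtwisted ones is preserved
by all stable homotopies. This matters for arguments that appeal to such
invariance, as in~\cite{Zu}. We make no claim about the {\em tame} stable
homotopies of~\cite{CFP}, nor about dimensions above three.

\begin{example}
Because of this conflict we outline a second, independent route to the last
sentence of Corollary~\ref{cor:contact}. It is not used later. Write
$S^3=V_0\cup([0,1]\times T^2)\cup V_1$ with solid tori $V_0,V_1$. Let $\alpha_n$
be a $T^2$-invariant contact form obtained from the standard form $\alpha_0$ by
$n$ full Lutz twists inside $V_0$. Invariant Hamiltonian structures
$d(h_1d\theta_1+h_2d\theta_2)$ correspond to immersed plane curves $h$, and
regular homotopies of curves of nonconstant slope lift to stable
homotopies~\cite[Proposition 6.1]{CV2}. Let $s_n$ be an invariant SHS that equals
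$(d\alpha_n,\alpha_n)$ on $V_0\cup V_1$ and whose curve over $[0,1]$ has one extra
loop, turning against the Lutz twists. By the Whitney--Graustein theorem the loop
cancels one twist, so $s_n$ is stably homotopic to $\alpha_{n-1}$. On $V_0$ the
structures $\ker\alpha_1$ and $\ker\alpha_2$ are overtwisted and homotopic rel
boundary as plane fields. Eliashberg's theorem~\cite{El}, applied inside $V_0$,
therefore connects $s_1$ to $s_2$, and hence $\alpha_0$ to $\alpha_1$.
\end{example}

{\bf Sketch of proof. }
We have to stabilize a family of Hamiltonian structures while keeping stable
those members that are stable already. Choose finitely many surfaces transverse
to the flow which together meet all orbits. They yield a framing whose
differential is concentrated near their boundary circles, which we call {\em
rings} (Section~\ref{sec:surfaces}). Such a framing would be stabilizing if a
neighbourhood of each ring consisted of closed orbits parallel to the ring. An
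exact deformation near a knot makes it such an orbit, and this deformation
preserves every framing that is positive along the knot
(Section~\ref{sec:knots}).

Our framings need not be positive along the rings. To correct this, we first
create long closed orbits, called {\em threads}, which cross each ring at many
points. By Poincar\'e recurrence this takes only a $C^0$-small perturbation. Near
a thread there is a $1$-form which vanishes on the flow, has differential
proportional to $\om$, and has any prescribed integral along the ring. Adding
these forms and an exact one makes all our framings positive along the rings at
once (Section~\ref{sec:proof}).

A given stabilizing form survives these deformations if they take place where
$f=d\lambda/\om$ is locally constant. We arrange this beforehand by a version for
families of the structure theorem of~\cite{CV1} (Section~\ref{sec:structure}).
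Contact topology is needed only for the corollaries (Section~\ref{sec:books}).

Catching all orbits by finitely many discs goes back to Wilson~\cite{Wi}.
Assembling sections from surfaces bounded by closed orbits is an idea of
Fried~\cite{Fr}, and the use of further closed orbits to gain positive linking
appears in~\cite{CDHR}.

\section{Turning a knot into a closed orbit}\label{sec:knots}

We fix a metric on $M$ with volume form $\vol$. All norms are $C^0$-norms. The
vector field $X$ {\em dual} to a $2$-form $\om$ is defined by $i_X\vol=\om$. Thus
$\om$ is closed iff $X$ preserves volume, and $\nu$ is a framing iff $\nu(X)>0$.

A {\em family} is a continuous map from a compact metric space $K$ to a space of
forms or vector fields with the $C^\infty$-topology. Suppose that every point of
$K$ has been assigned a neighbourhood. A {\em finite cover} $(k_i,\psi_i)$ then
consists of finitely many points $k_i\in K$ and continuous functions
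$\psi_i:K\to[0,1]$ such that $\supp\psi_i$ lies in the neighbourhood assigned to
$k_i$ and the interiors of the sets $\{\psi_i=1\}$ cover $K$. The forms that
stabilize a given $\om$ make up a convex set. Hence families of stabilizing forms
defined locally in $K$ can be patched by a partition of unity on $K$.

A {\em tube} around a knot $C$ is a closed tubular neighbourhood
$N\cong S^1\times D^2$ with positively oriented coordinates $(\theta,x,y)$ in
which $C=\{x=y=0\}$. We write $x+iy=re^{i\phi}$ and
$$
   \om_*:=dx\wedge dy .
$$
The field $X_*$ dual to $\om_*$ is a positive multiple of $\p_\theta$. Let
$P_\phi\subset N$ be the closed annulus at angle $\phi$, which has $C$ as one
boundary circle. A vector field is {\em positively transverse to $P_\phi$} if
$\cos\phi\,dy-\sin\phi\,dx$ is positive on it at every point of $P_\phi$,
including the points of $C$. This is a $C^0$-open condition.

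\begin{lemma}\label{lem:close}
Let $\om_k$ be a family of closed $2$-forms with dual fields $X_k$. Let $N$ be a
tube around $C$, $W$ a neighbourhood of $C$, and $\delta>0$. Then there is a family
of $1$-forms $\gamma_k$ with support in $W\cap\inn N$ and $|\gamma_k|<\delta$ such
that the fields $X_{k,s}$ dual to $\om_k+s\,d\gamma_k$, $s\in[0,1]$, satisfy:
\begin{itemize}
\item[(a)] at each point of $N$, the vector $X_{k,s}$ lies within $\delta$ of the
segment from $X_k$ to $X_*$;
\item[(b)] $X_{k,1}=X_*$ on a neighbourhood of $C$ that does not depend on $k$;
\item[(c)] if $X_k$ is positively transverse to $P_\phi$, then
$d\phi(X_{k,s})\ge0$ on $P_\phi\setminus C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m_u(\theta,x,y):=(\theta,ux,uy)$ and $Z:=x\p_x+y\p_y$. On $N$ the forms
$$
   \alpha_k:=\int_0^1m_u^*(i_Z\om_k)\,\frac{du}{u},\qquad
   \alpha_*:=\tfrac12r^2d\phi
$$
are primitives of $\om_k$ and $\om_*$, and $|\alpha_*-\alpha_k|=O(r)$ uniformly in
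$k$. As in~\cite[Section 2]{CV2}, take a nonincreasing cutoff function $\chi(r)$
which equals $1$ near $0$ and for which both the support and $\sup|r\chi'(r)|$ are
as small as we please; a slowly varying function of $\log r$ will do. Put
$\gamma_k:=\chi(r)(\alpha_*-\alpha_k)$. Then $\gamma_k$ is small, and
$$
   \om_k+s\,d\gamma_k=(1-s\chi)\,\om_k+s\chi\,\om_*
   +s\chi'\,dr\wedge(\alpha_*-\alpha_k).
$$
The last term is $O(|r\chi'|)$. This proves (a) and (b).

For (c), write the pullback of $\om_k$ to $P_\phi$ as $w\,dr\wedge d\theta$. By
hypothesis $w$ has no zeroes. The form $\alpha_*$ pulls back to zero and $\alpha_k$
pulls back to $\bigl(\int_0^rw\,dr\bigr)d\theta$. So $\om_k+s\,d\gamma_k$ pulls back
to
$$
   \Bigl((1-s\chi)\,w-s\chi'\int_0^rw\,dr\Bigr)dr\wedge d\theta .
$$
Since $\chi'\le0$, this is a nonnegative multiple of $w\,dr\wedge d\theta$. Along
$P_\phi\setminus C$ the wedge product of $d\phi$ with a $2$-form depends only on the
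pullback of that form, and (c) follows.
\end{proof}

If $X_*$ is close to $X_k$ along $C$, then by (a) the deformation can be made
$C^0$-small. Knots of this kind pass through every point.

\begin{lemma}\label{lem:thread}
Let $X$ be dual to a Hamiltonian structure, $O\subset M$ an open invariant set,
$p\in O$ and $\delta>0$. Then there is an embedded closed curve $c:\R/T\Z\to O$
through $p$ with $|\dot c-X\circ c|<\delta$. Moreover, every embedded closed curve
$c$ has a tube in which $X_*=\dot c$ along the core.
\end{lemma}

\begin{proof}
Choose a flow box $D\times[-a,a]\subset O$ with $p=(0,0)$ and $X=\p_z$, where $z$ is
the last coordinate. Let $D'\subset D$ be a small disc around $0$. By Poincar\'e
recurrence some orbit segment runs from $(q,a)$ to $(q',-a)$ with $q,q'\in D'$. It
lies in $O$. Close it up by a path $z\mapsto(q(z),z)$, where $q(z)=q'$ near $-a$,
$q(0)=0$ and $q(z)=q$ near $a$. If $D'$ is small, we can keep $|dq/dz|$ small. As
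$\dim M=3$, a $C^1$-small perturbation makes this closed curve embedded and keeps
$p$ on it.

For the last assertion take $\theta$ to be the parameter of $c$, and scale the
normal coordinates so that $\vol=d\theta\wedge dx\wedge dy$ along the core.
\end{proof}

\section{Framings from transverse surfaces}\label{sec:surfaces}

A {\em transversal} for a nowhere vanishing vector field $X$ is a compact embedded
cooriented surface with boundary to which $X$ is positively transverse. A finite
collection $\cS$ of transversals is {\em complete} if every orbit meets the interior
of one of them. Different members of $\cS$ may intersect. By transversality and
compactness of $M$, completeness persists under $C^1$-small perturbations of $X$ and
of the surfaces.

\begin{lemma}\label{lem:framing}
Let $\cS$ be complete for each member of a family $X_k$, and suppose that the boundary
circles $C$ of the surfaces in $\cS$ are pairwise disjoint. Then there exist
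arbitrarily thin disjoint tubes $N_C$ and a family of $1$-forms $\nu_k$ with
$\nu_k(X_k)>0$ such that:
\begin{itemize}
\item[(a)] $d\nu_k=0$ outside the tubes, and on $N_C$ we have
$$
   d\nu_k=\kappa'(r)\,b(\phi)\,dr\wedge d\phi,
$$
where $b\ge0$ and $0\le\kappa\le1$ do not depend on $k$, $\kappa=0$ near $C$, and
$\kappa=1$ near $\p N_C$;
\item[(b)] $dy(X_k)>0$ on $N_C$, and $X_k$ is positively transverse to
$P_\phi\subset N_C$ for all $\phi\in\supp b$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $S\in\cS$ slightly beyond its boundary to a surface $\hat S$. Choose a function
$x$ on $\hat S$ with regular value $0$ such that $S=\{x\ge0\}$. Thicken $\hat S$ to
$\hat S\times[-y_0,y_0]$, with last coordinate $y$, so that $dy(X_k)>0$. Near each
boundary circle of $S$ we complete $x,y$ to positively oriented coordinates
$(\theta,x,y)$.

Choose $s>0$ so small that $s\max x<y_0$ and $(dy-u\,dx)(X_k)>0$ for all $|u|\le s$.
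Let $h:\R\to\R$ satisfy $h'\ge0$, $h'(0)>0$ and $\supp h'\subset[-s,s]$. Define
$$
   \Theta_S:=d\bigl(h(y/x)\bigr)=\frac{h'(y/x)}{x}\Bigl(dy-\frac yx\,dx\Bigr)
   \quad\text{on }\{x>0\},
$$
and extend it by zero. This is a smooth closed form on $M\setminus\p S$. We have
$\Theta_S(X_k)\ge0$, with strict inequality on the interior of $S$. Near $\p S$ it has
the form $b(\phi)d\phi$, where $b\geq0$ is supported in
$\{\cos\phi>0,\ |\tan\phi|\le s\}$. Hence (b) holds in all sufficiently thin tubes.

By compactness we can take the tubes so thin that every orbit of every $X_k$ meets some
$S\in\cS$ outside the tubes around $\p S$. Let $\kappa_S$ equal a cutoff function
$\kappa(r)$ as in (a) on these tubes, and $1$ elsewhere. Then
$\Theta:=\sum_S\kappa_S\Theta_S$ is smooth on $M$, and its differential is as in (a).
The function $u_k:=\Theta(X_k)$ is nonnegative, and it is positive somewhere on every
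orbit.

We finish with the usual averaging argument, cf.~\cite{Sch}. Let $\Phi_k^t$ be the flow
of $X_k$. By compactness there is $T>0$ such that $\int_0^Tu_k\circ\Phi_k^t\,dt>0$ on
$M$ for all $k$. Put
$$
   F_k:=\int_0^T\Bigl(1-\frac tT\Bigr)u_k\circ\Phi^t_k\,dt,\qquad \nu_k:=\Theta+dF_k .
$$
Integration by parts gives $\nu_k(X_k)=\frac1T\int_0^Tu_k\circ\Phi_k^t\,dt>0$.
\end{proof}

\section{A structure theorem for families}\label{sec:structure}

Let $(\om_k,\lambda_k)$, $k\in K$, be a family in $\SHS_\eta(M)$, with dual fields
$X_k$ and $d\lambda_k=f_k\om_k$. Since $df_k\wedge\om_k=0$, the function $f_k$ is a
first integral of $X_k$. We call the family {\em layered} if there is a closed set
$Y\subset K\times M$ whose slices $Y_k\subset M$ have the following properties:
\begin{itemize}
\item[(L1)] $Y_k$ is invariant under $X_k$, and $f_k$ is locally constant on
$M\setminus Y_k$;
\item[(L2)] there are finitely many transversals for $X_k$ whose boundaries miss $Y_k$
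and whose interiors together meet every orbit in $Y_k$.
\end{itemize}
The aim of this section is the following result.

\begin{theorem}\label{thm:layered}
Every family in $\SHS_\eta(M)$ is homotopic in $\SHS_\eta(M)$ to a layered family.
\end{theorem}

For a single SHS, the structure theorem of~\cite{CV1} makes $f$ locally constant
outside integrable regions by changing only $\lambda$. In a family we also perturb $\om$,
so that the slope of the flow varies across many invariant tori. Tori of this kind play a
similar role in~\cite{CV1,CR,CEP}. We need three lemmas. The first is due to Cieliebak
and Volkov (see~\cite[Proposition 5.2]{CV2}), and we include its short proof.

Let $P$ be the operator that sends an exact $2$-form to its coexact primitive. It is
continuous in the $C^\infty$-topology. By elliptic $L^p$-estimates with $p>3$ it is also
bounded in the $C^0$-norm.

\begin{lemma}\label{lem:flat}
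Let $(\om,\lambda)$ be a SHS with $d\lambda=f\om$, and let $v\in\R$. Then there are a
framing $\mu$ of $\om$, a constant $c$ and an open interval $I\ni v$ such that
$d\mu=c\,\om$ on $f^{-1}(I)$.
\end{lemma}

\begin{proof}
Consider smooth functions $\sigma$ on a compact interval containing $v$ and $f(M)$ in its
interior. The form $\sigma(f)\om$ is closed, and the linear map
$\Psi(\sigma):=[\sigma(f)\om]\in H^2(M;\R)$ is $C^0$-continuous. The functions that are
constant near $v$ form a $C^0$-dense subspace $E$. As $H^2(M;\R)$ has finite dimension,
$\Psi$ maps some finite dimensional subspace $E_0\subset E$ isomorphically onto the whole
image of $\Psi$. Now $\Psi({\rm id})=[d\lambda]=0$. Approximating ${\rm id}$ by an element
of $E$ and subtracting a small element of $E_0$, we find $\sigma\in E$ with
$\Psi(\sigma)=0$ arbitrarily close to ${\rm id}$. Then
$\mu:=\lambda+P\bigl((\sigma(f)-f)\om\bigr)$ is a framing with $d\mu=\sigma(f)\om$.
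\end{proof}

Next we make this uniform. Fix $\rho$ with $|f_k|<\rho-1$ for all $k$.

\begin{lemma}\label{lem:uniform}
There is $\eps\in(0,1)$ with the following property. Let $\gamma_k$ be a family of
$1$-forms with $|\gamma_k|,|d\gamma_k|<\eps$, let $k_0\in K$, and let
$I\subset[-\rho,\rho]$ be a closed interval of length at most $\eps$. Then for $k$ near
$k_0$ there is a family of framings $\mu_k$ of $\om_k+d\gamma_k$ such that
$$
   d\mu_k=c\,(\om_k+d\gamma_k)\quad\text{on }f_k^{-1}(I)
$$
for a constant $c$.
\end{lemma}

\begin{proof}
For $(l,v)\in K\times[-\rho,\rho]$ apply Lemma~\ref{lem:flat} to $(\om_l,\lambda_l)$ and
$v$ to get $\mu$, $c$ and an interval $I_1$. Let $I_2\ni v$ be an open interval with
compact closure in $I_1$, and set
$$
   \mu_k:=\mu+c\,\bigl(P(\om_k-\om_l)+\gamma_k\bigr).
$$
There are an open neighbourhood $U$ of $l$ and $\eps'>0$ such that, for $k\in U$ and
$|\gamma_k|,|d\gamma_k|<\eps'$, the form $\mu_k$ is a framing of $\om_k+d\gamma_k$ and
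$f_k^{-1}(I_2)\subset f_l^{-1}(I_1)$. The required equation then holds on
$f_k^{-1}(I_2)$. Cover $K\times[-\rho,\rho]$ by finitely many of the sets $U\times I_2$,
and take $\eps$ smaller than the corresponding numbers $\eps'$ and than a Lebesgue number
of the cover.
\end{proof}

Now let $\om$ be a Hamiltonian structure on $J\times T^2$, where $J$ is a compact interval
with coordinate $z$, and suppose that $X$ is tangent to the tori $T_z=\{z\}\times T^2$.
Then $\om=dz\wedge\beta$ with $\beta:=i_{\p_z}\om$, and $\beta$ restricts to a closed form
on each $T_z$. Let $w(z)\in H^1(T^2;\R)$ be its class. We call $\om$ {\em twisted} at $z$
if $w(z)$ and $w'(z)$ are linearly independent. The next lemma is a variant
of~\cite[Proposition 6.1]{CV2} that needs no $T^2$-invariance.

\begin{lemma}\label{lem:glue}
Suppose that $\om$ is twisted at all $z\in J$ and is stabilized by $\mu_0$ and by $\mu_1$.
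Then it is stabilized by a form $\mu$ that equals $\mu_0$ near one end of $J\times T^2$
and $\mu_1$ near the other. The form $\mu$ depends continuously on $(\om,\mu_0,\mu_1)$.
\end{lemma}

\begin{proof}
Fix $\chi:J\to[0,1]$ equal to $0$ near the first end and to $1$ near the second. The form
$\nu:=\mu_1-\mu_0$ is closed on each $T_z$, because $\om$ vanishes there. Since $w,w'$ is a
basis of $H^1(T^2;\R)$, there are unique functions $a(z),e(z)$ with
$$
   \chi'\,[\nu|_{T_z}]+a\,w'=e\,w .
$$
Hence there is a unique function $G$, with mean zero on each $T_z$, such that
$\chi'\nu+a\,\p_z\beta-e\beta$ and $dG$ have the same restriction to each $T_z$. In other
words,
$$
   dz\wedge(\chi'\nu+a\,\p_z\beta)=e\,\om+dz\wedge dG .
$$
The functions $a,e,G$ vanish where $\chi'$ does. Put
$$
   \mu:=\mu_0+\chi\nu+a\beta+G\,dz .
$$
Using $d\beta=dz\wedge\p_z\beta$ we find
$$
   d\mu=(1-\chi)\,d\mu_0+\chi\,d\mu_1+(a'+e)\,\om,
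$$
which is a multiple of $\om$. Since $\beta(X)=dz(X)=0$, we also have
$\mu(X)=(1-\chi)\mu_0(X)+\chi\mu_1(X)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layered}]
Let $\eps$ be as in Lemma~\ref{lem:uniform}. Throughout this proof $f_k$ refers to the
original family.

{\bf Step 1: Choice of tori. }
Fix $k_0\in K$. By Sard's theorem there is a finite set $V\subset(-\rho,\rho)$ of regular
values of $f_{k_0}$ which cuts $[-\rho,\rho]$ into intervals shorter than $\eps/2$. For
$v\in V$, each component $T$ of $f_{k_0}^{-1}(v)$ is a closed orientable surface tangent to
$X_{k_0}$, hence a torus. The form $\lambda_{k_0}|_T$ is closed and positive on $X_{k_0}$.
Approximating it by a closed form with rational periods, as in~\cite{Ti}, we get a
fibration $p:T\to S^1$ with $dp(X_{k_0})>0$. Extend $p$ to a neighbourhood of $T$ by a
retraction onto $T$. Let $J_v$ be a short closed interval around $v$. For $k$ near $k_0$,
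the function $z=f_k$ and the retraction identify $f_k^{-1}(J_v)$ with
$J_v\times f_{k_0}^{-1}(v)$, and on this set $dp(X_k)>0$. The classes $w_k(z)$ of $\om_k$
therefore satisfy
\begin{equation}\label{eq:indep}
   w_k(z)\wedge[dp]\ne0
\end{equation}
on each component.

Choose a finite cover $(k_a,\psi_a)$, with associated sets $V_a$. Move each $v\in V_a$
slightly within the interior of $J_v$ and then shrink $J_v$ around it. In this way we make
the intervals $J_v$ pairwise disjoint, also for different indices $a$, while the gaps of
each $V_a$ remain shorter than $\eps/2$.

{\bf Step 2: Twisting. }
Fix a compactly supported function $q$ with $q''(0)=0$ and $q'''(0)=1$. For $A,s>0$ put
$Q_v(z):=As^3q\bigl((z-v)/s\bigr)$. For fixed $A$ and small $s$ this function is
$C^2$-small and supported in the interior of $J_v$. For $v\in V_a$ and
$k\in\supp\psi_a$ define on $f_k^{-1}(J_v)$
$$
   \gamma_k:=\psi_a(k)\,Q_v'(z)\,dp,\qquad
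   \sigma_k:=\psi_a(k)\bigl(zQ_v'(z)-Q_v(z)\bigr)dp,
$$
and let both forms vanish everywhere else. Then $d\sigma_k=f_k\,d\gamma_k$. So for small
$s$ the pairs
$$
   (\om_k+t\,d\gamma_k,\ \lambda_k+t\sigma_k),\qquad t\in[0,1],
$$
form a homotopy in $\SHS_\eta(M)$ along which $f_k$ does not change, and
$|\gamma_k|,|d\gamma_k|<\eps$. Write $\hat\om_k:=\om_k+d\gamma_k$. If $\psi_a(k)=1$ and
$v\in V_a$, then its classes are $\hat w_k=w_k+Q_v''[dp]$, and so
$$
   \hat w_k(v)\wedge\hat w_k'(v)=w_k(v)\wedge w_k'(v)+A\,w_k(v)\wedge[dp].
$$
By~\eqref{eq:indep} and compactness we can choose $A$ so that this never vanishes. Then we
choose $s$. Finally, we choose $\delta\in(0,\eps/4)$ so that the intervals
$J'_v:=[v-\delta,v+\delta]$ lie in $\inn J_v\cap(-\rho,\rho)$, and $\hat\om_k$ is twisted on
$f_k^{-1}(J'_v)$ whenever $v\in V_a$ and $\psi_a(k)=1$.

{\bf Step 3: The new stabilizing forms. }
Define the closed set
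$$
   Y:=\bigcup_a\bigcup_{v\in V_a}\bigl\{(k,x)\in K\times M\mid\psi_a(k)=1,\ f_k(x)\in J'_v\bigr\}.
$$
Each $Y_k$ is invariant under the flow of $\hat\om_k$. Since
$dp\wedge\hat\om_k=dp\wedge\om_k>0$ on $f_k^{-1}(J_v)$, the annuli $J_v\times p^{-1}(0)$ are
transversals whose interiors meet all orbits in $f_k^{-1}(J'_v)$. Their boundaries lie in
$f_k^{-1}(\p J_v)$ and so miss $Y_k$. This gives (L2).

Let $k_0$ be an interior point of $\{\psi_a=1\}$. For each pair $v<v'$ of consecutive
elements of $V_a$, Lemma~\ref{lem:uniform} gives, for $k$ near $k_0$, forms on
$f_k^{-1}([v-\delta,v'+\delta])$ that stabilize $\hat\om_k$ with constant proportionality
factor. These regions cover $M$ and overlap in the twisted regions $f_k^{-1}(J'_v)$, where
we glue the forms by Lemma~\ref{lem:glue}. For $k$ near $k_0$ we obtain forms on $M$ that
stabilize $\hat\om_k$, with a factor that is locally constant off $Y_k$. This property is
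preserved by a partition of unity on $K$. So we get a family $\hat\lambda_k$ such that
$(\hat\om_k,\hat\lambda_k)$ is layered. Linear interpolation from $\lambda_k+\sigma_k$ to
$\hat\lambda_k$ completes the homotopy.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We will deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:layered}, McDuff's h-principle,
and the following extension result.

\begin{proposition}\label{prop:extend}
Let $\om_k$, $k\in K$, be a family in $\HS_\eta(M)$. Let $K_0\subset K$ be closed, possibly
empty, and let $(\om_k,\lambda_k)$, $k\in K_0$, be a layered family of SHS. Then there are a
homotopy $\om_{k,t}$ in $\HS_\eta(M)$ with $\om_{k,0}=\om_k$ and a family of forms
$\lambda_{k,t}$ stabilizing $\om_{k,t}$, defined for
$$
   (k,t)\in\bigl(K_0\times[0,1]\bigr)\cup\bigl(K\times\{1\}\bigr),
$$
such that $\lambda_{k,0}=\lambda_k$ for $k\in K_0$.
\end{proposition}

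\begin{proof}
Let $Y$ be the set from the definition of a layered family. We regard it as a closed subset
of $K\times M$, so $Y_k=\emptyset$ for $k\notin K_0$. A compact set that misses $Y_{k_0}$
also misses $Y_k$ for $k$ near $k_0$. If $k\in K_0$ and $\gamma$ is a $1$-form supported in
$M\setminus Y_k$, then (L1) gives
\begin{equation}\label{eq:follow}
   d(\lambda_k+f_k\gamma)=f_k\,(\om_k+d\gamma).
\end{equation}

{\bf Step 1: Rings and constants. }
Let $k_0\in K$. Every orbit of $X_{k_0}$ meets the interior of one of the transversals in
(L2), or of a small transverse disc in $M\setminus Y_{k_0}$. By compactness, finitely many of
these surfaces form a complete collection, and its boundary misses $Y_{k_0}$. Both properties
persist for $k$ near $k_0$. We thus get a finite cover $(k_i,\psi_i)$ and collections $\cS_i$
which, for all $k\in\supp\psi_i$, are complete for $X_k$ and have boundary disjoint from $Y_k$.

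After a small perturbation the boundary circles of all surfaces in all the $\cS_i$ are pairwise
disjoint. We call these circles {\em rings}. A ring of $\cS_i$ is {\em active at $k$} if
$k\in\supp\psi_i$. Lemma~\ref{lem:framing} gives tubes $N_C$ around the rings and framings
$\nu^i_k$ of $\om_k$ for $k\in\supp\psi_i$. We take the tubes so thin that all of them are
pairwise disjoint and $N_C\cap Y_k=\emptyset$ whenever $C$ is active at $k$. In each $N_C$ we
normalize $\theta\in\R/\Z$, and we let
$$
   A_C:=\{y=0,\ |x|\le r_C/2\}\subset N_C,
$$
where $r_C$ is the radius of the tube. The {\em reference forms at $k$} are the forms $\nu_k^i$
with $k\in\supp\psi_i$, together with $\lambda_k$ if $k\in K_0$. There is at least one for
every $k$.

By compactness there are positive constants $m,\Lambda,\eps,\tau$ such that the following holds
for every $k$ and every smooth vector field $X'$ with $|X'-X_k|<\eps$.
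\begin{itemize}
\item[(i)] Each reference form $\nu$ at $k$ satisfies $\nu(X')>3m$ on $M$ and
$|\nu(\p_\theta)|<\Lambda-2$ along all rings.
\item[(ii)] If $C$ is active at $k$, then $dy(X')>0$ on $N_C$, and $X'$ is positively transverse
to $P_\phi\subset N_C$ for $\phi\in\supp b$.
\item[(iii)] If $C$ is active at $k$, then the flow of $X'$ embeds $A_C\times[-\tau,\tau]$ into
$\inn N_C$.
\end{itemize}
For (iii), use the uniform bound on $|X'|$ to choose $\tau$ so that orbits starting on $A_C$ stay
in $\inn N_C$ for $|t|\le2\tau$. During this time $y$ is strictly increasing by (ii), so they do
not meet $A_C$ again.

Choose an integer $n$ with
\begin{equation}\label{eq:n}
   \frac{2\Lambda}{n\tau}<m,
\end{equation}
and cut every ring into $n$ arcs of $\theta$-length $1/n$.

{\bf Step 2: Threads. }
Let $k_0\in K$. For every arc of every ring that is active at $k_0$, Lemma~\ref{lem:thread} gives
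an embedded closed curve $c$ in $M\setminus Y_{k_0}$ through an interior point of the arc, with
$|\dot c-X_{k_0}|<\eps/4$. We call the curve a {\em thread} and the chosen point its {\em base
point}. By (ii) the thread is not tangent to the ring there. For $k$ near $k_0$ we have:
\begin{itemize}
\item every ring active at $k$ is active at $k_0$, and $|X_k-X_{k_0}|<\eps/2$;
\item each of these threads misses $Y_k$ and satisfies $|\dot c-X_k|<\eps/4$.
\end{itemize}
Choose a finite cover $(k'_j,\psi'_j)$ for these neighbourhoods, and let $\cL_j$ be the set of
threads chosen for $k'_j$. We slide the base points slightly along their arcs to make them
distinct. By general position we may then assume that all threads are pairwise disjoint, and that
each of them meets the union of all rings only in its base point.

Take disjoint tubes around the threads with $X_*=\dot c$ along the cores. For each thread $L$,
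Lemma~\ref{lem:close} applied to the family $\om_k$ gives forms $\gamma_k^L$. Put
$$
   \tilde\gamma_k:=\sum_j\psi'_j(k)\sum_{L\in\cL_j}\gamma^L_k .
$$
We take $W$ and $\delta$ in the lemma so small that the support of $\tilde\gamma_k$ misses $Y_k$
and, by part (a), the fields dual to $\om_k+s\,d\tilde\gamma_k$, $s\in[0,1]$, differ from $X_k$ by
less than $\eps/2$. By (i) these fields have no zeroes. For $k\in K_0$ we also make
$f_k\tilde\gamma_k$ so small that adding $sf_k\tilde\gamma_k$ to $\lambda_k$ changes the two
quantities in (i) by less than $m$ and $1$, respectively. By~\eqref{eq:follow},
\begin{equation}\label{eq:first}
   \bigl(\om_k+s\,d\tilde\gamma_k,\ \lambda_k+sf_k\tilde\gamma_k\bigr),\qquad s\in[0,1],
\end{equation}
is then a homotopy of SHS for $k\in K_0$.

Let $\tilde\om_k:=\om_k+d\tilde\gamma_k$, with dual field $\tilde X_k$. Among the reference forms we
now replace $\lambda_k$ by $\tilde\lambda_k:=\lambda_k+f_k\tilde\gamma_k$. Every reference form $\nu$
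at $k$ then satisfies
\begin{equation}\label{eq:ref}
   \nu(\tilde X_k)>2m\ \text{ on }M,\qquad |\nu(\p_\theta)|<\Lambda-1\ \text{ along all rings}.
\end{equation}

{\bf Step 3: Positivity along the rings. }
We construct a family of $1$-forms $\zeta_k$, $k\in K$, and a neighbourhood $W$ of the union of all
rings such that
\begin{itemize}
\item[(Z1)] $d\zeta_k$ is a pointwise multiple of $\tilde\om_k$ and vanishes on $W$;
\item[(Z2)] $|\zeta_k(\tilde X_k)|<m$ on $M$;
\item[(Z3)] $\zeta_k(\p_\theta)=\Lambda$ along every ring that is active at $k$.
\end{itemize}
These conditions are convex. So by a partition of unity it suffices to treat those $k$ with
$\psi'_j(k)=1$ for one fixed $j$.

Let $L\in\cL_j$. By Lemma~\ref{lem:close}(b) there is a thin tube $S^1\times D$ around $L$ on which
$\tilde\om_k=dx\wedge dy$ for all these $k$. If $D$ is small enough, the union of the rings meets
this tube in one short segment through the base point. The segment lies in the interior of the arc
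belonging to $L$, and it projects diffeomorphically onto a properly embedded arc $\Gamma\subset D$.
Choose a $1$-form with compact support in $\inn D$ which is closed near $\Gamma$ and whose
restriction to $\Gamma$, oriented by the ring, is nonnegative with integral $\Lambda/n$. In local
coordinates $(u_1,u_2)$ with $\Gamma=\{u_2=0\}$ one can take $g_1(u_1)g_2(u_2)du_1$, with bump
functions $g_1,g_2$ and $g_2=1$ near $0$. Let $\sigma_L$ be the pullback of this form to
$S^1\times D$, extended by zero. Then $\sigma_L(\tilde X_k)=0$, and $d\sigma_L$ is a multiple of
$\tilde\om_k$ which vanishes near all rings. Put $\sigma:=\sum_{L\in\cL_j}\sigma_L$.

Let $C$ be a ring that is active at $k'_j$. On each of its $n$ arcs, the forms $\sigma|_C$ and
$\Lambda\,d\theta$ are nonnegative and have integral $\Lambda/n$. Hence
$$
   \Lambda\,d\theta-\sigma|_C=dG_C\qquad\text{with}\qquad|G_C|\le\Lambda/n .
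$$
Since $|\tilde X_k-X_{k'_j}|<\eps$, property (iii) at the parameter $k_j'$ applies to the flow
$\tilde\Phi^t_k$ of $\tilde X_k$. Choose bump functions $e_1$ on $(-r_C/2,r_C/2)$ and $e_2$ on
$(-\tau,\tau)$, with values in $[0,1]$, such that $e_1(0)=e_2(0)=1$ and $|e_2'|\le2/\tau$. Define a
function $F_{C,k}$ with support in $N_C$ by
$$
   F_{C,k}\bigl(\tilde\Phi_k^t(\theta,x,0)\bigr):=G_C(\theta)\,e_1(x)\,e_2(t).
$$
It equals $G_C$ on $C$, and $|dF_{C,k}(\tilde X_k)|<m$ by~\eqref{eq:n}. The tubes $N_C$ are disjoint,
and every ring active at $k$ is active at $k'_j$. Therefore
$$
   \zeta_k:=\sigma+\sum_{C\text{ active at }k'_j}dF_{C,k}
$$
satisfies (Z1--3).

{\bf Step 4: Turning the rings into orbits. }
Let $\nu$ be a reference form at $k$. By~\eqref{eq:ref}, (Z2) and (Z3),
$$
   (\nu+\zeta_k)(\tilde X_k)>m\ \text{ on }M,\qquad
   (\nu+\zeta_k)(\p_\theta)>1\ \text{ along the rings active at }k .
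$$
By compactness we can shrink $W$ and find $m'\in(0,m)$, independent of $k$ and $\nu$, such that
$(\nu+\zeta_k)(X_*)>m'$ on $W\cap N_C$ whenever $C$ is active at $k$. Apply Lemma~\ref{lem:close} to the
family $\tilde\om_k$, the tube $N_C$ and this $W$. It gives forms $\gamma_k^C$, and we put
$$
   \gamma_k:=\sum_i\psi_i(k)\sum_{C\text{ ring of }\cS_i}\gamma_k^C .
$$
The forms $\nu+\zeta_k$ are already fixed and uniformly bounded. So by part (a) of the lemma, for small
$\delta$ they exceed $m'/2$ on the fields dual to $\tilde\om_k+s\,d\gamma_k$, $s\in[0,1]$. In particular
these $2$-forms are Hamiltonian structures for all $k\in K$.

The dual fields are bounded independently of $\delta\le1$, and $|\gamma_k|<\delta$. Hence for small
$\delta$ and $k\in K_0$ the second entry of
\begin{equation}\label{eq:second}
   \bigl(\tilde\om_k+s\,d\gamma_k,\ \tilde\lambda_k+\zeta_k+sf_k\gamma_k\bigr),\qquad s\in[0,1],
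\end{equation}
is a framing of the first. The support of $\gamma_k$ misses $Y_k$, so by~\eqref{eq:follow} the
differential of this framing is $f_k(\tilde\om_k+s\,d\gamma_k)+d\zeta_k$. Since $\gamma_k$ is supported in
$W$, property (Z1) shows that $d\zeta_k$ is a multiple of $\tilde\om_k+s\,d\gamma_k$, for every $k\in K$.
Thus~\eqref{eq:second} is a homotopy of SHS.

{\bf Step 5: Stabilizing the whole family. }
Let $\hat\om_k:=\tilde\om_k+d\gamma_k$, with dual field $\hat X_k$. Fix $i$ and consider those $k$ with
$\psi_i(k)=1$. By Lemma~\ref{lem:close}(b) there is $r_1>0$ such that $\hat\om_k=\om_*$ on
$\{r\le r_1\}\subset N_C$ for every ring $C$ of $\cS_i$. We may assume that the functions $\kappa$ of
Lemma~\ref{lem:framing} vanish on $[0,r_1]$. Let $\hat\kappa(r)\in[0,1]$ equal $0$ near $r=0$ and $1$ for
$r\ge r_1$, so that $\hat\kappa\ge\kappa$. Define
$$
   \mu_k^i:=\nu^i_k+\zeta_k+\sum_{C\text{ ring of }\cS_i}(\hat\kappa-\kappa)(r)\,b(\phi)\,d\phi .
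$$
Each summand is smooth and has compact support in $\inn N_C\setminus C$. It is nonnegative on $\hat X_k$, by
(ii) for $X'=\tilde X_k$ and Lemma~\ref{lem:close}(c). By Step 4 we have $(\nu_k^i+\zeta_k)(\hat X_k)>0$, so
$\mu_k^i$ is a framing of $\hat\om_k$. By Lemma~\ref{lem:framing}(a),
$$
   d\mu_k^i=d\zeta_k+\sum_{C\text{ ring of }\cS_i}\hat\kappa'(r)\,b(\phi)\,dr\wedge d\phi .
$$
The first term is a multiple of $\hat\om_k$ by Step 4. The others are supported where
$\hat\om_k=r\,dr\wedge d\phi$. Hence $\mu_k^i$ stabilizes $\hat\om_k$. A partition of unity yields a family
$\mu_k$ stabilizing $\hat\om_k$ for all $k\in K$.

{\bf Step 6: Concatenation. }
The homotopy $\om_{k,t}$ has four stages. It moves linearly from $\om_k$ to $\tilde\om_k$, rests, moves
linearly to $\hat\om_k$, and rests again. All changes are exact. For $k\in K_0$ the stabilizing form
follows~\eqref{eq:first} in the first stage and~\eqref{eq:second} in the third. In the second stage it moves
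linearly from $\tilde\lambda_k$ to $\tilde\lambda_k+\zeta_k$, and in the fourth from
$\tilde\lambda_k+\zeta_k+f_k\gamma_k$ to $\mu_k$. For $t=1$ we take $\lambda_{k,1}:=\mu_k$ for all $k\in K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
McDuff's theorem (\cite{McD}, see also~\cite[Section 2]{CV1}) says that the inclusion of $\HS_\eta(M)$ into the
space of all nowhere vanishing $2$-forms is a homotopy equivalence. Duality identifies the latter with the space
of nowhere vanishing vector fields, and the Reeb field of $(\om,\lambda)$ is a positive multiple of the field dual
to $\om$. So it suffices to show that
$$
   \Pi:\SHS_\eta(M)\to\HS_\eta(M),\qquad(\om,\lambda)\mapsto\om
$$
is a weak homotopy equivalence.

Let $d\ge0$, and consider a map $D^d\to\HS_\eta(M)$ together with a lift of its restriction to $\p D^d$. We must
deform this pair, through pairs of the same kind, until the lift extends over $D^d$. By Theorem~\ref{thm:layered}
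and the homotopy extension property we may assume that the lift is a layered family.
Proposition~\ref{prop:extend} with $(K,K_0)=(D^d,\p D^d)$ then gives the required deformation.

The last assertion of the theorem asks for a smooth path. Two SHS in $\SHS_\eta(M)$ with homotopic Reeb fields are
joined by a path in $\HS_\eta(M)$. We can take it smooth, because $\HS_\eta(M)$ is open in an affine space. For
$K=[0,1]$, smooth cutoff functions and partitions of unity on $K$ make all the constructions above smooth in the
parameters. We obtain a piecewise smooth path in $\SHS_\eta(M)$ between the two SHS, and a reparametrization makes
it smooth. The converse is clear.
\end{proof}

\section{Consequences for open books}\label{sec:books}

Besides statement (1) of the introduction, we use the following results on positive cooriented contact structures.
\begin{itemize}
\item Each homotopy class of cooriented plane fields contains an overtwisted contact structure, which is unique up
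to isotopy (Eliashberg~\cite{El}).
\item Each overtwisted contact structure is supported by an open book with planar pages (Etnyre~\cite{Et}).
\item Two open books support isotopic contact structures iff they become isotopic after positive stabilizations
(Giroux~\cite{Gir}; see~\cite{BHH,LV} for complete proofs).
\item If an open book supports $\xi$, then its negative stabilizations support $\xi\#\xi_-$, where $\xi_-$ is the
overtwisted structure on $S^3$ supported by the negative Hopf band (see Giroux--Goodman~\cite{GG}).
\end{itemize}
We identify the homotopy class of a cooriented plane field with that of a positively transverse vector field.

\begin{lemma}\label{lem:class}
If an open book supports a contact form $\alpha$ and positively supports a SHS $(\om,\lambda)$, then $\ker\alpha$
and $\ker\lambda$ are homotopic.
\end{lemma}

\begin{proof}
Both Reeb fields are positively transverse to the pages away from the binding and positively tangent to the
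binding. Hence the linear homotopy between them has no zeroes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:book}]
The condition is necessary by Lemma~\ref{lem:class}. Suppose that it holds. By (1) the open book positively
supports a SHS in the class $[\om]$. By Lemma~\ref{lem:class} and Theorem~\ref{thm:main} this SHS is stably
homotopic to $(\om,\lambda)$.

For existence, take an overtwisted contact structure homotopic to $\ker\lambda$ and a planar open book supporting
it. Positive stabilizations along arcs that join different boundary components make the binding connected and do
not change the contact structure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
Let $\xi_0,\xi_1$ be the contact structures of the two open books. By Lemma~\ref{lem:class} and
Theorem~\ref{thm:main}, the two SHS are stably homotopic iff $\xi_0$ and $\xi_1$ are homotopic as plane fields. We
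now argue as in~\cite{GG}. Connected sum with $\xi_-$ acts on the set of homotopy classes by an element of
$\pi_3(S^2)$, hence bijectively. So the condition holds iff $\xi_0\#\xi_-$ and $\xi_1\#\xi_-$ are homotopic. These
structures are overtwisted, so they are homotopic iff they are isotopic. This in turn holds iff the two negatively
stabilized open books have isotopic positive stabilizations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contact}]
Apply Theorem~\ref{thm:main} with $\eta=0$, and use that every homotopy class of cooriented plane fields contains
an overtwisted contact structure.
\end{proof}

\end{document}
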